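\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\renewcommand{\O}{\mc{O}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\w}{\mathfrak{w}}

\title[Optimal degree conditions for adjoint line bundles]{The Optimal Degree Conditions for Global Generation of Adjoint Line Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14C20; Secondary 14F18, 14B05}

\begin{document}

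\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$, and suppose that $L^d\cdot Z\geq V_d$ for every $d$-dimensional subvariety $Z$ through a point $x$. We determine, up to the boundary, all vectors $(V_1,\dots,V_n)$ which force every klt adjoint bundle $K_X+\Delta+L$ to be generated at $x$. They are those whose largest log-convex minorant $(V_d')$ satisfies $\sum V'_{d-1}/V'_d<1$. We also find a chain of subvarieties of small degree through every base point. Finally we show that, even for ample line bundles, the condition in one dimension can never be traded for stronger conditions in the others.
\end{abstract}

\maketitle

\section{Introduction}
All varieties are defined over $\mb{C}$.

Numerical criteria for global generation of adjoint line bundles grew out of Reider's theorem \cite{Reider} and the following conjecture from \cite{Fujita}.

\begin{conj}[Fujita]\label{conj:F}
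If $H$ is an ample line bundle on a smooth projective $n$-fold $X$, then $K_X+mH$ is globally generated for $m\geq n+1$.
\end{conj}

Dimensions $3$, $4$ and $5$ are due to Ein and Lazarsfeld \cite{EL}, Kawamata \cite{Kawamata}, and Ye and Zhu \cite{YZ2}. In general, the quadratic bound of Angehrn and Siu \cite{AS} was lowered by Heier \cite{Heier}, by Ghidelli and Lacini \cite{GL}, and by Han \cite{Han}, who reached $m\geq 1.777\,n$. A recent preprint of OpenAI \cite{OpenAI} proves Conjecture \ref{conj:F} in every dimension.

Many of the earlier results do not require the polarization to be a multiple. They only bound the degrees of subvarieties from below, as in the following two theorems.

\begin{theorem}[{Angehrn--Siu, Koll\'ar \cite[Theorem 5.8]{Kollar}}]\label{thm:AS}
Let $L$ be an ample line bundle on a smooth projective $n$-fold $X$. If $L^d\cdot Z>\sigma_d^d$ for every $d$-dimensional subvariety $Z\ni x$, where $\sigma_d>0$ and $\sum_{d=1}^n d/\sigma_d\leq1$, then $K_X+L$ is generated at $x$.
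\end{theorem}

\begin{theorem}[Ye--Zhu \cite{YZ}]\label{thm:YZ}
For $n=5$, the same conclusion holds if $L^5>7^5$ and $L^d\cdot Z\geq7^d$ for every subvariety $Z\ni x$ of dimension $d\leq4$.
\end{theorem}

The numerical form of Conjecture \ref{conj:F}, recalled in \cite{YZ}, has the hypotheses $L^n>n^n$ and $L^d\cdot Z\geq n^d$. These are one choice of bounds among many, because the bounds in different dimensions can compensate for each other. The aim of this paper is to find all the choices that work.

We use the setting in which such criteria are usually applied. An \emph{adjoint datum} consists of a smooth projective $n$-fold $X$, a point $x$, an effective $\mb{Q}$-divisor $\Delta$ with $(X,\Delta)$ klt at $x$, a nef and big $\mb{Q}$-divisor $L$, and a line bundle $M\equiv K_X+\Delta+L$. Given $V=(V_1,\dots,V_n)\in\mb{R}_{>0}^n$, the datum \emph{satisfies} $V$ if
\[L^d\cdot Z\geq V_d\quad\text{for every subvariety $Z\ni x$ of dimension $d$, $1\leq d\leq n$.}\]
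Put $V_0=1$. Define $b_1\leq\dots\leq b_n$ by requiring $d\mapsto\log(b_1\cdots b_d)$ to be the largest convex minorant of $d\mapsto\log V_d$ on $\{0,\dots,n\}$. Note that $b_1\cdots b_d=V_d$ if $d=n$ or $b_d<b_{d+1}$. Set
\[\rho(V)=\frac1{b_1}+\dots+\frac1{b_n}.\]
For a log-convex sequence, $\rho(V)=1/V_1+V_1/V_2+\dots+V_{n-1}/V_n$.

\begin{theorem}\label{thm:main}
Let $V\in\mb{R}^n_{>0}$.
\begin{enumerate}
\item If $\rho(V)<1$, then $M$ is generated at $x$ for every adjoint datum satisfying $V$. The same holds if $\rho(V)=1$ and $L^n>V_n$.
\item If $\rho(V)>1$, there is an adjoint datum satisfying $V$, with $L$ ample and $(X,\Delta)$ klt, for which $x$ is a base point of $M$. If $\rho(V)=1$ and the $b_i$ are integers, there is one with a base point at $x$ in which $\Delta=0$, $L$ is a nef and big line bundle and $M=K_X+L$.
\end{enumerate}
\end{theorem}

The case $b_1=\dots=b_n=n$ of (1) is the numerical form of Conjecture \ref{conj:F}. On a $5$-fold, the vector $(7,49,343,2401,16808)$ of Theorem \ref{thm:YZ} can be replaced, for instance, by any of
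\[(5,25,125,625,3126),\quad(4,16,64,274,16808),\quad(2,16,128,1024,8193).\]
We stress that (2) holds for all vectors, log-convex or not. The shape of $\rho$ recalls the lower bound of Demailly and Pham for log canonical thresholds \cite{DP}, which we do not use.

The subvarieties responsible for a base point can be taken to be nested. This gives a statement of Reider type in all dimensions.

\begin{theorem}\label{thm:chain}
Suppose that $L$ is ample and $x$ is a base point of $M$. Then there are subvarieties $\{x\}=Z_0\subsetneq Z_1\subsetneq\dots\subsetneq Z_k=X$, of dimensions $d_j$, such that the numbers
\[\beta_j=\Big(\frac{L^{d_j}\cdot Z_j}{L^{d_{j-1}}\cdot Z_{j-1}}\Big)^{1/(d_j-d_{j-1})}\]
satisfy $\beta_1<\dots<\beta_k$ and $\sum_{j=1}^k(d_j-d_{j-1})/\beta_j\geq1$.
\end{theorem}

The examples in Theorem \ref{thm:main} (2) use $\mb{Q}$-divisors or non-ample line bundles. For ample line bundles with $\Delta=0$ we do not find the exact set of vectors, but we prove the following.

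\begin{theorem}\label{thm:ample}
For each of the following conditions there are a smooth projective $n$-fold $X$, an ample line bundle $L$ and a base point $x$ of $K_X+L$ for which the condition holds.
\begin{enumerate}
\item Given $1\leq d\leq n$ and $R>0$: every subvariety $Z\subseteq X$ of dimension $d$ has $L^d\cdot Z\geq d^d$, and every subvariety of any other positive dimension has $L$-degree at least $R$.
\item Given a log-convex $V$ with $V_1\geq1$ and $\rho(V)\geq4$: $L$ satisfies $V$ at $x$.
\item Given $n\geq5$: $L^d\cdot Z>d^d$ for every subvariety $Z\subseteq X$ of every dimension $d\geq1$.
\end{enumerate}
\end{theorem}

By (1), every criterion needs $V_d>d^d$ for each $d$, however large the other entries are. In particular, for $n\geq3$ no lower bounds on $L^n$ and on the degrees of curves suffice. By (3), these necessary conditions together are not sufficient.

Our proof of global generation combines three known ideas. The first is the deficit function of Ein and Helmke \cite{Ein,Helmke}, which is also the main tool of \cite{YZ}. The second is the passage to a general point of a log canonical center, from \cite{AS}. The third is the use of divisors made from bases of linear series \cite{FO,BJ}, chosen compatibly with two filtrations at once as in \cite{AZ}. Bases, lattice point counts and semicontinuity over flag varieties also occur in \cite{OpenAI}, where an exponential average of vanishing orders is minimized. We instead cut down centers one at a time, keeping all bases in play. A weighted deficit can then be estimated at general points of each center, and the multiplicities of the centers never appear.

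Section \ref{sec:def} introduces the weighted deficit and proves that it drops when a center is cut. Section \ref{sec:series} supplies the linear series used for cutting. Section \ref{sec:gg} proves the positive results, and Section \ref{sec:ex} constructs the examples.

\section{Weighted Deficits and Log Canonical Centers}\label{sec:def}
Fix an adjoint datum with $L$ ample. A \emph{valuation} is a positive rational multiple $v$ of the order along a prime divisor over $X$. We write $A(v)$ for its log discrepancy with respect to $X$ and $c(v)\subset X$ for its closed center. A \emph{boundary} is a formal sum $G=\sum c_i\mathfrak{a}_i$ of nonzero ideals with coefficients in $\mb{Q}_{\geq0}$, and $v(G)=\sum c_iv(\mathfrak a_i)$. Effective $\mb{Q}$-divisors are boundaries. We say that $G$ is \emph{lc at} $z$ if $v(G)\leq A(v)$ whenever $z\in c(v)$. If equality holds for such a $v$, then $v$ is an \emph{lc place} and $c(v)$ is an \emph{lc center}.

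We recall three facts.
\begin{enumerate}
\item[(I)] If $G$ is lc at $z$, every component through $z$ of the intersection of two lc centers is an lc center \cite[Proposition 1.5]{Kawamata}.
\item[(C)] On a log resolution of $G$, the union of the prime divisors $E$ with $\operatorname{ord}_E(G)\geq A(E)$ meets each fiber in a connected set \cite[Theorem 5.48]{KM}.
\item[(S)] If $G_\tau$ is an algebraic family of boundaries with fixed coefficients, the set of pairs $(z,\tau)$ such that $G_\tau$ is not lc at $z$ is Zariski closed \cite{DK}, \cite[Section 9.5.D]{Laz}.
\end{enumerate}
Facts (I) and (C) are usually stated for divisors. They extend to boundaries by replacing each ideal, locally, by the average of many general elements.

The first lemma is a form of inversion of adjunction.

\begin{lemma}\label{lem:restrict}
Let $G$ be lc at $z$, and let $Z\ni z$ be $X$ or an lc center of $G$. Let $g_i,g_i'\in\O_{X,z}$ be finitely many germs with $g_i\equiv g_i'\not\equiv0$ modulo $I_Z$, and put $B=\sum\dv g_i$ and $B'=\sum\dv g_i'$. If $G+tB'$ is not lc at $z$, then neither is $G+tB$.
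\end{lemma}

\begin{proof}
We may assume $Z\neq X$, and we work near $z$. Let $c<t$ be maximal such that $G'=G+cB'$ is lc at $z$. Then $Z$ is an lc center of $G'$, and $G'$ has an lc center through $z$ inside the support of $B'$. By (I), it has an lc center $Z'\ni z$ inside $Z\cap\operatorname{Supp}B'$.

Take a log resolution of $G$, $B'$ and $I_Z$ which extracts lc places of $G'$ with centers $Z$ and $Z'$. Let $\mc S$ be the set of its prime divisors which are lc places of $G'$ with center contained in $Z$. For $0<\delta'\ll\delta\ll1$, the set $\mc S$ consists exactly of the divisors in (C) for the boundary $(1-\delta')G'+\delta I_Z$. So their union meets the fiber over $z$ in a connected set. The order of $B'$ is zero on the member with center $Z$ and positive on the member with center $Z'$. Hence there are $E_1,E_2\in\mc S$, meeting at a point over $z$, with $\operatorname{ord}_{E_1}B'=0<\operatorname{ord}_{E_2}B'$.

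Let $v$ be the monomial valuation with weights $(m,1)$ along the component of $E_1\cap E_2$ through that point. It is an lc place of $G'$, and $z\in c(v)$. We have $v(I_Z)\geq m$, while $v(g_i')=\operatorname{ord}_{E_2}g_i'$ does not depend on $m$. For large $m$ this gives $v(g_i)=v(g'_i)$ for all $i$. Therefore $v(G+tB)=A(v)+(t-c)v(B')>A(v)$.
\end{proof}

\begin{Def}
A \emph{system} $\mc W$ is a finite list of pairs $(W_j,t_j)$, where $W_j\subseteq H^0(X,m_jL)$ is a nonzero subspace, $m_jL$ is Cartier and $t_j\in\mb{Q}_{\geq0}$. A \emph{member} of $\mc W$ is a divisor
\[G=\Delta+\sum_jt_j\sum_{s\in\mc B_j}\dv s,\qquad \mc B_j\text{ a basis of }W_j.\]
Put $S_{\mc W}(v)=\max_Gv(G)$. The system is \emph{lc at} $z$ if all its members are. In that case a \emph{center} of $\mc W$ through $z$ is either $X$ or a subvariety $c(v)\ni z$ with $S_{\mc W}(v)=A(v)$.
\end{Def}

The maximum $S_{\mc W}(v)$ is attained by any bases compatible with the filtrations that $v$ induces on the $W_j$. Two filtrations of a finite dimensional vector space have a common compatible basis. Hence
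\begin{equation}\label{eq:two}
\text{for any $v,v'$, some member $G$ has $v(G)=S_{\mc W}(v)$ and $v'(G)=S_{\mc W}(v')$.}
\end{equation}

Let $\mb F$ be the product of the complete flag varieties of the $W_j$. For $F=(F_j^i)\in\mb F$ put $G_F=\Delta+\sum_jt_j\sum_{i\geq1}\mathfrak b(F_j^i)$, where $\dim F_j^i=i$ and $\mathfrak b$ denotes the base ideal. The number $v(\mathfrak b(F^i_j))$ is at most the $i$-th largest value of $v$ on a compatible basis of $W_j$, with equality if the flag refines the filtration. Thus
\begin{equation}\label{eq:flag}
S_{\mc W}(v)=\max_{F\in\mb F}v(G_F).
\end{equation}
Since $\mb F$ is projective, (S) shows that the locus where $\mc W$ is lc is open.

\begin{lemma}\label{lem:cut}
Let $\mc W$ be lc at $x$, with a center $Z\ni x$. Let $W\subseteq H^0(X,mL)$ be a subspace of dimension at least $2$ whose restriction to $Z$ is injective. Then there is $t\in\mb{Q}_{\geq0}$ such that the system $\mc W'$ obtained by appending $(W,t)$ is lc at $x$ and has a center $Z'$ with $x\in Z'\subsetneq Z$.
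\end{lemma}

\begin{proof}
For $t\in\mb Q_{\geq0}$ let $\mb F_t$ be the closed set of flags $F$, for the enlarged system with coefficient $t$, such that $G_F$ is not lc at $x$. These sets increase with $t$. The set $\mb F_0$ is empty. For large $t$ the set $\mb F_t$ is not empty, because a nonzero element of $W$ vanishes at $x$. Let $t_0=\inf\{t:\mb F_t\neq\emptyset\}$.

By the noetherian property, one flag $F$ lies in $\mb F_t$ for all $t>t_0$. So $t_0$ is the log canonical threshold at $x$ of the part of $G_F$ coming from $W$, with respect to the rest. It is therefore rational, and we take $t=t_0$. Then $\mc W'$ is lc at $x$. A valuation $v$ computing the threshold has $x\in c(v)$ and $S_{\mc W'}(v)=A(v)$, and it is positive on a nonzero element of $W$. Hence $Z\not\subseteq c(v)$.

If $Z=X$, take $Z'=c(v)$. Otherwise $Z$ is still a center of $\mc W'$, and by \eqref{eq:two} both $Z$ and $c(v)$ are lc centers of a single member. By (I), we can take for $Z'$ a component of $Z\cap c(v)$ through $x$.
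\end{proof}

Now let $U$ be an affine open set, $f_1,\dots,f_n\in\O(U)$ nonconstant functions, and $a_1,\dots,a_n$ positive rational numbers. Choose $N>0$ with all $N/a_i$ integral. For $z\in U$ define a boundary on $U$ by
\[\w_z=\tfrac1N\big((f_1-f_1(z))^{N/a_1},\dots,(f_n-f_n(z))^{N/a_n}\big),\]
so that $v(\w_z)=\min_i v(f_i-f_i(z))/a_i$.

\begin{Def}
If $\mc W$ is lc on $U$, its \emph{weighted deficit} at $z\in U$ is
\[\df_z(\mc W)=\inf\Big\{\frac{A(v)-S_{\mc W}(v)}{v(\w_z)}\ \Big|\ z\in c(v),\ v(\w_z)>0\Big\}\geq0.\]
\end{Def}

If the $f_i$ are local coordinates at $z$ and all $a_i=1$, this is the infimum of the Ein--Helmke deficits of the members of $\mc W$.

\begin{lemma}\label{lem:closed}
For every $\delta$, the set $\{z\in U:\df_z(\mc W)\leq\delta\}$ is closed.
\end{lemma}

\begin{proof}
Let $\gamma\in\mb Q_{\geq0}$. By \eqref{eq:flag}, we have $\df_z(\mc W)<\gamma$ if and only if $G_F+\gamma\w_z$ is not lc at $z$ for some $F\in\mb F$. This is a closed condition on $z$, by (S) and the properness of $\mb F$. Intersect over all $\gamma>\delta$.
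\end{proof}

Let $z$ be a smooth point of a $d$-dimensional subvariety $Z$, and suppose that $y_i=f_i-f_i(z)$, $i\leq d$, are local coordinates on $Z$ at $z$. Give $y_i$ the weight $a_i$. For a section $s$ not vanishing identically on $Z$, let $\gamma(s)$ be the least weight of a monomial in the Taylor series of $s|_Z$ at $z$.

\begin{prop}\label{prop:drop}
Let $\mc W'$ be obtained from $\mc W$ by appending $(W,t)$, and assume that $\mc W'$ is lc on $U$. Let $Z$ be a center of $\mc W$ on which $W$ restricts injectively, and let $z\in Z\cap U$ be as above. Then, for every basis $\mc B$ of $W$,
\[\df_z(\mc W')\leq\df_z(\mc W)-t\sum_{s\in\mc B}\gamma(s).\]
\end{prop}

\begin{proof}
Let $g_s$ be a local equation of $s\in\mc B$ at $z$. Modulo $I_Z$ it is congruent to an element $g_s'$ of the ideal of $\O_{X,z}$ generated by the monomials in $y_1,\dots,y_d$ of weight at least $\gamma(s)$. Thus $v(g_s')\geq\gamma(s)\,v(\w_z)$ whenever $z\in c(v)$. Put $B=\sum\dv g_s$, $B'=\sum\dv g'_s$ and $\beta=t\sum\gamma(s)$.

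Let $\gamma\in\mb Q_{\geq0}$ satisfy $\gamma+\beta>\df_z(\mc W)$. There is a valuation $v$ with $z\in c(v)$ and $A(v)<S_{\mc W}(v)+(\gamma+\beta)v(\w_z)$. By \eqref{eq:two} there is a member $G$ of $\mc W$ with $v(G)=S_{\mc W}(v)$ which, if $Z\neq X$, has $Z$ as an lc center. Then $G+\gamma\w_z+tB'$ is not lc at $z$.

It follows that $G+\gamma\w_z+tB$ is not lc at $z$. This is clear if $G+\gamma\w_z$ is not lc at $z$. Otherwise Lemma \ref{lem:restrict} applies to $G+\gamma\w_z$, for which $Z$ is still $X$ or an lc center. Near $z$, the divisor $G+tB$ is a member of $\mc W'$, so $\df_z(\mc W')<\gamma$. This excludes $\gamma=0$, so $\beta\leq\df_z(\mc W)$. Now let $\gamma$ decrease to $\df_z(\mc W)-\beta$.
\end{proof}

\section{Linear Series on Subvarieties}\label{sec:series}
Fix $\ell>0$ with $\ell L$ very ample, and a section $\sigma\in H^0(X,\ell L)$ with $\sigma(x)\neq0$. A copy of $\dv\sigma$ can be removed from a divisor without changing it near $x$. The next lemma shows that, after doing so, the degree of a basis is asymptotically at most its total weighted order.

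\begin{lemma}\label{lem:series}
Let $Z\ni x$ be a subvariety of dimension $d\geq1$, and let $\varepsilon>0$. There are a filtered subspace $W\subseteq H^0(X,m\ell L)$ of dimension at least $2$, for some $m$, which restricts injectively to $Z$, and a number $\lambda\in\mb Q_{>0}$ with the following properties.
\begin{enumerate}
\item For every basis $\mc B$ compatible with the filtration, $\sum_{s\in\mc B}\dv s$ is the sum of a nonnegative multiple of $\dv\sigma$ and an effective divisor $\mb Q$-linearly equivalent to $\lambda L$.
\item Let $a_1,\dots,a_d\in(0,1]$ satisfy $a_1\cdots a_d\,(L^d\cdot Z)\geq1$. For every smooth point of $Z$ and all local coordinates there, with weights $a_i$, some basis $\mc B$ of $W$ has $\sum_{s\in\mc B}\gamma(s)\geq\lambda/(1+\varepsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h(i)$ be the rank of the restriction map $H^0(X,i\ell L)\to H^0(Z,i\ell L)$. Then $h(i)=(L^d\cdot Z)(i\ell)^d/d!+O(i^{d-1})$. Since $\sigma|_Z\neq0$, we can choose successively subspaces $W^{(i)}\subseteq H^0(X,i\ell L)$ of dimension $h(i)$, restricting injectively to $Z$, with $\sigma W^{(i-1)}\subseteq W^{(i)}$. Let $W=W^{(m)}$, filtered by the subspaces $\sigma^jW^{(m-j)}$, and write $h=h(m)$. The sum of the divisors of a compatible basis contains $\sum_{i<m}h(i)$ copies of $\dv\sigma$. So (1) holds with
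\[\lambda=\ell\Big(mh-\sum_{i=0}^{m-1}h(i)\Big)=\Big(\frac d{d+1}+o(1)\Big)\,m\ell\, h.\]

For (2), order the monomials by weight, breaking ties lexicographically. Choose a basis whose Taylor series on $Z$ have distinct lowest exponents $u_1,\dots,u_h\in\mb Z_{\geq0}^d$. The cubes $u_i+[0,1]^d$ form a set of volume $h$ in the positive orthant. The integral of $a\cdot u$ over such a set is at least its integral over the simplex $\{a\cdot u\leq\theta\}$ of volume $h$. Here $\theta^d=d!\,h\,a_1\cdots a_d\geq d!\,h/(L^d\cdot Z)$, and the integral over the simplex is $\frac d{d+1}\theta h$. Hence
\[\sum_i a\cdot u_i\ \geq\ h\Big(\frac d{d+1}\Big(\frac{d!\,h}{L^d\cdot Z}\Big)^{1/d}-\frac d2\Big)=\Big(\frac d{d+1}+o(1)\Big)\,m\ell\, h.\]
This bound does not depend on $a$, on the point or on the coordinates. It remains to take $m$ large.
\end{proof}

\section{Generation of Adjoint Line Bundles at a Point}\label{sec:gg}
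A \emph{chain} is a set of positive dimensional subvarieties through $x$ which contains $X$ and is totally ordered by inclusion. A vector $a\in\mb R_{>0}^n$ is \emph{admissible} for a chain if $a_1\cdots a_d\,(L^d\cdot Z)\geq1$ for every $Z$ in the chain, where $d=\dim Z$.

\begin{prop}\label{prop:core}
Assume that $L$ is ample, and that there is $c<1$ such that every chain has an admissible vector with $\sum a_i\leq c$. Then $M$ is generated at $x$.
\end{prop}

\begin{proof}
After increasing $c$ slightly, we may take the admissible vectors to be rational. Fix $\varepsilon>0$ with $(1+\varepsilon)c<1$.

\emph{Step 1: cutting down to $x$.} Let $\mc W_0$ be the empty system, whose only member is $\Delta$, and let $Y_0=X$. Suppose that $\mc W_j$ is lc at $x$ and has a center $Y_j\ni x$ of positive dimension. Take $W_j$ and $\lambda_j$ from Lemma \ref{lem:series}, applied to $Y_j$. By Lemma \ref{lem:cut} we can append a pair $(W_j,t_j)$ so that the new system $\mc W_{j+1}$ is lc at $x$ and has a center $Y_{j+1}$ with $x\in Y_{j+1}\subsetneq Y_j$. The process ends with $Y_k=\{x\}$. Put $\lambda=\sum_{j<k}t_j\lambda_j$.

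\emph{Step 2: $\lambda<1$.} Let $a$ be admissible for the chain $\{Y_0,\dots,Y_{k-1}\}$, with $\sum a_i\leq c$. Choose an affine neighborhood $U$ of $x$ on which $\mc W_k$, and hence every $\mc W_j$, is lc. Choose $f_1,\dots,f_n\in\O(U)$ such that, for each $j<k$, the first $\dim Y_j$ of them give local coordinates at a general point of $Y_j$. General linear functions for an embedding of $U$ will do. We claim that
\begin{equation}\label{eq:ind}
\df_z(\mc W_j)\leq\sum_{i=1}^na_i-\frac1{1+\varepsilon}\sum_{i<j}t_i\lambda_i\qquad\text{for all }z\in Y_j\cap U.
\end{equation}
At a general point $z$ of $X$, the monomial valuation with weights $a_i$ in the coordinates $f_i-f_i(z)$ has $A(v)=\sum a_i$ and $v(\w_z)=1$. With Lemma \ref{lem:closed}, this proves the case $j=0$.

Assume \eqref{eq:ind} for $j$. By Proposition \ref{prop:drop} and Lemma \ref{lem:series} (2), the bound for $\mc W_{j+1}$ holds at a general point of $Y_j$. By Lemma \ref{lem:closed} it holds on all of $Y_j\cap U$, and in particular on $Y_{j+1}\cap U$. This proves the claim. Since $\df_x(\mc W_k)\geq0$, we get $\lambda\leq(1+\varepsilon)c<1$.

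\emph{Step 3: vanishing.} Let $v$ have center $\{x\}$ and satisfy $S_{\mc W_k}(v)=A(v)$. In each $W_j$ choose a basis compatible both with $v$ and with the filtration of Lemma \ref{lem:series}. Removing the multiples of $\dv\sigma$, we obtain an effective $D\sim_{\mb Q}\lambda L$ such that $\Delta+D$ is lc at $x$ and has $\{x\}$ as an lc center.

For rational $0<\delta'\ll\delta\ll1$, let $\mc J$ be the multiplier ideal of $\Delta+(1-\delta')D+\delta\mathfrak m_x$. As $(X,\Delta)$ is klt at $x$, the point $x$ is an isolated point of the zero scheme of $\mc J$. The sheaf $\mathfrak m_x\otimes\O_X(\ell L)$ is globally generated and $(1-\delta')\lambda+\delta\ell<1$. So Nadel vanishing \cite[Section 9.4]{Laz} gives $H^1(X,M\otimes\mc J)=0$, and a nonzero element of the fiber of $M$ at $x$ lifts to a global section.
\end{proof}

\begin{theorem}\label{thm:crit}
Let $b_1,\dots,b_n$ be positive numbers, in any order, with $\sum1/b_i<1$. If an adjoint datum has $L^d\cdot Z\geq b_1\cdots b_d$ for all subvarieties $Z\ni x$ of dimension $d\geq1$, then $M$ is generated at $x$.
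\end{theorem}

\begin{proof}
Write $L\sim_{\mb Q}L'+E$ with $L'$ ample and $E$ effective. For small rational $\eta>0$ replace $\Delta$ and $L$ by
\begin{equation}\label{eq:perturb}
\Delta+\eta E\quad\text{and}\quad L_\eta=(1-\eta)L+\eta L'.
\end{equation}
This is an adjoint datum with the same $M$, and $L_\eta$ is ample. Moreover $L_\eta^d\cdot Z\geq(1-\eta)^dL^d\cdot Z$. The vector $a_i=1/((1-\eta)b_i)$ is admissible for every chain, and its sum is less than $1$ for small $\eta$. Apply Proposition \ref{prop:core}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
We have $V_d\geq b_1\cdots b_d$, so Theorem \ref{thm:crit} applies if $\rho(V)<1$. If $\rho(V)=1$ and $L^n>V_n$, first increase $b_n$ slightly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
Suppose that there are no such subvarieties. Given a chain, form the lower convex hull of $(0,0)$ and the points $(d,\log(L^d\cdot Z))$, where $Z$ runs over the chain and $d=\dim Z$. Its vertices give subvarieties $Z_0\subsetneq\dots\subsetneq Z_k$ with $\beta_1<\dots<\beta_k$. The vector with $a_i=1/\beta_j$ for $d_{j-1}<i\leq d_j$ is admissible for the original chain, and $\sum a_i<1$ by assumption.

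All degrees lie in $\ell^{-n}\mb Z_{>0}$. By Dickson's lemma, the degree vectors of chains with a given set of dimensions have finitely many minimal elements in the product order. An admissible vector stays admissible when degrees increase. So finitely many vectors with sum less than $1$ serve for all chains. By Proposition \ref{prop:core}, $x$ is not a base point, a contradiction.
\end{proof}

\begin{rmk}
Theorem \ref{thm:AS} follows by taking $1/b_i=\sum_{d\geq i}1/\sigma_d$ and increasing $b_n$ slightly. The choice $b_d=d(d+1)$ gives the condition $L^d\cdot Z\geq d!\,(d+1)!$, which does not depend on $n$.
\end{rmk}

\section{Adjoint Line Bundles with Base Points}\label{sec:ex}
For a vector $V$ which is not log-convex, we need a base point although all subvarieties of certain dimensions have very large degree. We construct a hypersurface in a bundle of weighted projective spaces over a curve. The base point comes from the residue theorem on the curve. The degrees are bounded by specialization, a technique familiar from the study of subvarieties of very general hypersurfaces.

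\begin{prop}\label{prop:ex}
Let $n\geq2$ and $R>0$. Let $a_1\geq\dots\geq a_n$ be positive integers with greatest common divisor $1$, and put $\alpha=\sum a_i$ and $b_i=\alpha/a_i$. There are a normal projective $n$-fold $X$, a smooth point $x$, and a nef and big $\mb Q$-Cartier Weil divisor $L$ such that:
\begin{enumerate}
\item[(i)] every section of $\O_X(K_X+L)$ vanishes at $x$;
\item[(ii)] $L^d\cdot Z\geq b_1\cdots b_d$ for every subvariety $Z\ni x$ of dimension $d\geq1$;
\item[(iii)] if $1\leq d<n$ and $a_d=a_{d+1}$, then $L^d\cdot Z\geq R$ for every subvariety $Z\subset X$ of dimension $d$.
\end{enumerate}
If the $b_i$ are integers, then $L$ is Cartier. If all $a_i=1$, then $X$ is smooth.
\end{prop}

\begin{proof}
\emph{Step 1: the ambient bundle.} By a \emph{weighted bundle} on a scheme $B$ we mean a vector bundle $\mc E$ of rank $n$ with an increasing filtration such that, for suitable local frames $z_1,\dots,z_n$, the $m$-th step is spanned by the $z_i$ with $a_i\leq m$. Give $z_i$ the weight $a_i$. Let $\mc A_m\subset\operatorname{Sym}\mc E$ be spanned by the monomials of weight at most $m$. Write $\mc A_m=\O_B\oplus\mc A_m^+$, where $\mc A^+_m$ consists of the polynomials without constant term. Then
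\[\pi:\mc P=\operatorname{Proj}\bigoplus_{m\geq0}\mc A_m\longrightarrow B\]
is a locally trivial bundle with fiber the well-formed space $\mb P=\mb P(a_1,\dots,a_n,1)$. The last coordinate is $w=1\in\mc A_1$. The complement of $D_\infty=\{w=0\}$ is the vector bundle $\operatorname{Spec}\operatorname{Sym}\mc E$. Put
\[L=\alpha D_\infty-\pi^*\det\mc E.\]
This class is $\mb Q$-Cartier, and it is Cartier if every $a_i$ divides $\alpha$.

Let $N$ be a common multiple of the $a_i$ with $\O_{\mb P}(N)$ very ample. The positive dimensional subvarieties of $\mb P$ of $\O(\alpha)$-degree less than $R$ form a bounded family, say of dimension at most $\kappa\geq0$. Fix a multiple $e$ of $N$ with $e/N\geq\kappa+2$, and an integer $s\geq RN^n$.

\emph{Step 2: a nodal base.} Let $B_0$ be a nodal curve consisting of $C_0\cong\mb P^1$ and disjoint irreducible rational curves $C_1,\dots,C_s$, each attached to $C_0$ at one point. Each $C_\nu$, $\nu\geq1$, has one node labeled $*$, and one node labeled $(i,l)$ for every pair $i\neq l$ with $a_i\geq a_l$. Fix a point $p\in C_0$ which is smooth on $B_0$.

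On the normalization of $B_0$ take a line bundle $\mc M$ of large degree on every component, and the weighted bundle $\bigoplus\mc M^{a_i}$. Trivialize $\mc M$ at the preimages of the nodes. Glue the two fibers over each node as follows:
\begin{itemize}
\item by the identity at the attaching points;
\item by a diagonal matrix with multiplicatively independent entries at a node $*$;
\item by $z_i\mapsto z_i+z_l$, fixing the other coordinates, at a node $(i,l)$.
\end{itemize}
These maps respect the filtration, so we get a weighted bundle $\mc E$ on $B_0$.

The pullback of $\mc G=\mc A_e^+(p)$ to the normalization is a sum of line bundles of large degree. Hence $H^1(B_0,\mc G)=0$, the bundle $\mc G$ is globally generated, and the values of a section at the nodes can be prescribed. Let $f_0$ be the canonical section of $\O(p)$. Choose $f_+\in H^0(B_0,\mc G)$ such that, at each node $(i,l)$, the weighted form $f=f_0+f_+$ is a nonzero multiple of
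\begin{equation}\label{eq:node}
w^e-z_l^{e/a_l}.
\end{equation}

\emph{Step 3: the variety $X$, and the proof of} (i). Choose a projective smoothing $\mc B$ of $B_0$ over $\Lambda=\mb C[[t]]$. The point $p$ extends to a section. The filtered bundle $\mc E$ extends to $\mc B$: the obstructions lie in $H^2$ of a coherent sheaf on a curve, and Grothendieck's existence theorem applies. Let $B$ be the geometric generic fiber. Its ground field is abstractly isomorphic to $\mb C$, so it is enough to construct the example over that field.

Since $H^1(B_0,\mc G)=0$, the sections of $\mc G$ lift to $\mc B$, and they generate $\mc G$ there. The lifts of $f_+$ form a coset of $tH^0(\mc B,\mc G)$, which is Zariski dense in $H^0(B,\mc G)$. So we can choose a lift which is general over $B$. Let $X$ be the divisor $f_0+f_+=0$ in the bundle $\mc P$ over $B$, and let $x$ be the point of the zero section over $p$.

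The linear system spanned by $f_0$ and $H^0(B,\mc G)$ has $x$ as its only base point, and $X$ meets the zero section transversally there. By Bertini's theorem, $X$ is normal, is smooth wherever $\mc P$ is, and meets the singular locus of $\mc P$ in codimension at least $2$. It is irreducible because its fibers over $B$ are connected.

Containing a given positive dimensional subvariety of a fiber imposes at least $e/N+1$ conditions on forms of degree $e$, and so at least $e/N>\kappa+1$ conditions on $f_+$. Therefore
\begin{equation}\label{eq:vertical}
\text{every positive dimensional subvariety of a fiber of $X\to B$ has $L$-degree $\geq R$.}
\end{equation}

We have $K_{\mc P}\sim\pi^*(K_B+\det\mc E)-(\alpha+1)D_\infty$, and $X\sim eD_\infty+\pi^*p$ is Cartier. The sheaves $\O_{\mc P}(mD_\infty)$ are Cohen--Macaulay, so adjunction gives an exact sequence
\[0\to\O_{\mc P}(\pi^*K_B-D_\infty)\to\O_{\mc P}\big(\pi^*(K_B+p)+(e-1)D_\infty\big)\to\O_X(K_X+L)\to0.\]
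The first sheaf has no cohomology, because $\O_{\mb P}(-1)$ has none. So every section of $K_X+L$ comes from the middle sheaf. On the zero section that sheaf is $\O_B(K_B+p)$, and all sections of $\O_B(K_B+p)$ vanish at $p$ by the residue theorem. This proves (i).

\emph{Step 4: specialization, and the proof of} (ii). Let $Z\subseteq X$ be a subvariety of dimension $d\geq1$. After a finite extension of $\Lambda$ it is defined over the fraction field. Its closure $\mc Z$ has a special fiber $Z_0$, which is an effective $d$-cycle on the hypersurface $X_0=\{f=0\}$ over $B_0$. We have $L^d\cdot Z=L^d\cdot Z_0$.

Over the normalization of $B_0$ we have $L=\alpha H$ with $H=D_\infty-\pi^*\mc M$, and $z_i$ is a global section of $a_iH$. The only common zero of the $z_i$ on the pullback of $X_0$ is the specialization $x_0$ of $x$, and they are local coordinates on $X_0$ at $x_0$. Hence the Cartier divisor $NH$ is nef on that pullback. Every component of $Z_0$ therefore has $L$-degree either $0$ or at least $N^{-n}$. In particular $L$ is nef on $X$.

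If $x\in Z$, some component $\Gamma$ of $Z_0$ contains $x_0$. Cut $\Gamma$ with $d$ general linear combinations of the sections $z_i^{N/a_i}$. This shows that $(NH)^d\cdot\Gamma$ is at least the multiplicity of the ideal $\mathfrak q=(z_1^{N/a_1},\dots,z_n^{N/a_n})$ in $\O_{\Gamma,x_0}$.

Take the initial ideal of $\Gamma$ at $x_0$ for an order refining the weights. It is a monomial ideal of dimension $d$, so there are $d$ variables none of whose monomials belong to it. Those of weight less than $mN$ are linearly independent modulo $\mathfrak q^m$. Since $a_1,\dots,a_d$ are the largest weights, the multiplicity of $\mathfrak q$ is at least $N^d/(a_1\cdots a_d)$. Thus $L^d\cdot Z\geq L^d\cdot\Gamma\geq b_1\cdots b_d$. This proves (ii) and shows that $L$ is big.

\emph{Step 5: the proof of} (iii). Let $Z\subset X$ have dimension $1\leq d<n$ and $L^d\cdot Z<R$. We must show that $a_d>a_{d+1}$. By \eqref{eq:vertical}, $Z$ dominates $B$, so $\mc Z\to\mc B$ is surjective. Since $s\geq RN^n$, there is a curve $C=C_\nu$, $\nu\geq1$, such that every component of $Z_0$ whose image meets $C^\circ=C\setminus C_0$ has degree zero. None of these components lies in a fiber, because $L$ is ample on fibers.

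So $\mc Z\to\mc B$ is equidimensional at all points over $C^\circ$. As $\mc B$ is normal, it is universally open there, by Chevalley's criterion \cite[14.4.4]{EGA}. The pullback of $\mc Z$ to the normalization of $C^\circ$ therefore has no component in a fiber. Let $\Gamma$ be its closure over the normalization $\mb P^1$ of $C$. Each component of $\Gamma$ has dimension $d$ and $H$-degree zero. The two fibers of $\Gamma$ over a node of $C$ correspond under the gluing map.

The sections $z_i$ define a morphism $\psi:\Gamma\to\mb P(a_1,\dots,a_n)$ with $\psi^*\O(N)=NH$. It is finite on the fibers of $\pi$, and it is not generically finite on any component. So $(\psi,\pi)$ maps $\Gamma$ onto $T\times\mb P^1$, where $T$ is nonempty of pure dimension $d-1$. In particular $\psi$ maps every fiber of $\Gamma$ onto $T$.

The node $*$ shows that $T$ is invariant under a diagonal matrix whose powers are Zariski dense in the diagonal torus. Hence $T$ is a union of coordinate subspaces $T_J=\{z_j=0\text{ for }j\notin J\}$ with $|J|=d$. Fix one of them, and suppose that $l\in J$, $i\notin J$ and $a_i\geq a_l$. Lift a general point of $T_J$ to a fiber of $\Gamma$ over the node $(i,l)$. At the lifted point $z_l\neq0$, so $w\neq0$ by \eqref{eq:node}. The gluing map sends it to a point of $\Gamma$ at which $z_i$ and all $z_j$, $j\in J$, are nonzero. This is impossible, since no point of $T$ has $d+1$ nonzero coordinates.

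So $a_l>a_i$ whenever $l\in J$ and $i\notin J$. As $|J|=d$, this means $a_d>a_{d+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
For $n=1$ take $X=\mb P^1$ and $L=\O(1)$. Let $n\geq2$ and $\rho(V)>1$. Choose rational numbers $b'_1\leq\dots\leq b'_n$ close to $\rho(V)b_1,\dots,\rho(V)b_n$, with the same pattern of equalities and with $\sum1/b_i'=1$. Then $b_i'>b_i$. Apply Proposition \ref{prop:ex} to the primitive integer vector $a$ proportional to $(1/b_i')$, with $R>\max V_d$. For a subvariety $Z\ni x$ of dimension $d$ we get $L^d\cdot Z\geq b_1'\cdots b_d'>V_d$ if $d=n$ or $b_d<b_{d+1}$, and $L^d\cdot Z\geq R>V_d$ otherwise.

Let $\mu:X'\to X$ be a resolution which is an isomorphism over the smooth locus and has simple normal crossing exceptional divisor. Put $M=K_{X'}+\lceil\mu^*L\rceil$ and $\Delta=\lceil\mu^*L\rceil-\mu^*L$. The pair $(X',\Delta)$ is klt. Sections of $M$ push forward to sections of $K_X+L$, so they vanish at $x$. The perturbation \eqref{eq:perturb} makes the polarization ample, and for small $\eta$ the pair is still klt and the datum still satisfies $V$.

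If $\rho(V)=1$ and the $b_i$ are integers, take $b'=b$ and omit the perturbation. Then $L$ is Cartier and $\Delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ample}]
First note how to raise the dimension. Replace $(X,L)$ by $X\times\mb P^k$ with the polarization $L\boxtimes\O(R')$. The adjoint bundle still has a base point. A subvariety with positive dimensional image in $\mb P^k$ has degree at least $R'$, and any other subvariety lies in a copy of $X$. So it suffices to prove (1) for $n=d$ and (3) for $n=5$.

(1) For $d=1$ take $(\mb P^1,\O(1))$. For $d\geq2$ apply Proposition \ref{prop:ex} with all $a_i=1$. Then $X$ is smooth, $L$ is a line bundle with $L^d\geq d^d$, and all proper subvarieties of positive dimension have degree at least $R$. By the Nakai--Moishezon criterion, $L$ is ample.

(2) Let $c_i$ be the least power of $2$ with $c_i\geq b_i+1$. Since $b_i\geq1$, we have $c_i<4b_i$, and so $\sum1/c_i>1$. Let $P\subset\mb R^n_{\geq0}$ be defined by the inequalities
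\[\sum_{i:\,c_i\leq c}\frac c{c_i}\,u_i\leq c-1,\qquad c\in\{c_1,\dots,c_n\}.\]
Once the variables with $c_i<c$ are fixed, those with $c_i=c$ range over a standard simplex dilated by $c-1-\sum_{c_i<c}(c/c_i)u_i$. This factor is an integral affine function, and the earlier inequalities make it at least $1$. Hence $P$ is the lattice polytope of an ample line bundle $L$ on a toric tower $X$ of projective bundles.

Let $x$ be the fixed point corresponding to the vertex $0$. The sections of $K_X+L$ are spanned by the interior lattice points of $P$, and only $(1,\dots,1)$ could give a section not vanishing at $x$. That point is not in $P$, so $x$ is a base point.

Under the torus, a subvariety $Z\ni x$ of dimension $d$ degenerates to an invariant cycle which still contains $x$. So $L^d\cdot Z$ is at least $d!$ times the volume of some $d$-dimensional face of $P$ at $0$. The polytope $P$ contains $c_i-1$ times the $i$-th unit vector for every $i$. Therefore $L^d\cdot Z\geq b_1\cdots b_d=V_d$.

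(3) Let $\mc F$ be a stable bundle of rank $4$ and degree $-1$ on an elliptic curve. Let $X=\mb P(\O\oplus\mc F)$ be the bundle of one dimensional quotients, with tautological class $\xi$ and fiber $F$. Put $L=6\xi+2F$. Then $K_X+L\equiv\xi+F$ has degree $1$ on the elliptic curve given by the quotient $\O$, so it has a base point there.

The class $\zeta=\xi+F/4$ is nef, and $L=6\zeta+F/2$ is ample. A $d$-dimensional subvariety of a fiber has degree at least $6^d>d^d$. Any other one has degree at least $\frac d2\,6^{d-1}$. For $d=2,3,4,5$ this is $6,54,432,3240$, which exceeds $d^d$ in each case. Every curve has even degree, hence degree at least $2$.
\end{proof}

\begin{ex}
Consider the condition $L^d\cdot Z\geq\tau^d\,d!$ for all $Z\ni x$, where $\tau\geq1$. Here $\rho=h_n/\tau$, with $h_n=1+\frac12+\dots+\frac1n$. The condition implies generation at $x$ if $\tau>h_n$. It fails to do so for some adjoint datum if $\tau<h_n$, and for some ample line bundle with $\Delta=0$ if $\tau\leq h_n/4$. In particular, there is no absolute constant $C$ such that $L^d\cdot Z\geq(Cd)^d$ for all $Z\ni x$ forces $K_X+L$ to be generated at $x$.
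\end{ex}

\begin{thebibliography}{99}
\bibitem{AZ} H.~Abban and Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022), e15.
\bibitem{AS} U.~Angehrn and Y.-T.~Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995), 291--308.
\bibitem{BJ} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020), 107062.
\bibitem{DK} J.-P.~Demailly and J.~Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001), 525--556.
\bibitem{DP} J.-P.~Demailly and H.~H.~Pham, \emph{A sharp lower bound for the log canonical threshold}, Acta Math. \textbf{212} (2014), 1--9.
\bibitem{Ein} L.~Ein, \emph{Multiplier ideals, vanishing theorems and applications}, Proc. Sympos. Pure Math. \textbf{62}, Part 1 (1997), 203--219.
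\bibitem{EL} L.~Ein and R.~Lazarsfeld, \emph{Global generation of pluricanonical and adjoint linear series on smooth projective threefolds}, J. Amer. Math. Soc. \textbf{6} (1993), 875--903.
\bibitem{FO} K.~Fujita and Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018), 511--521.
\bibitem{Fujita} T.~Fujita, \emph{On polarized manifolds whose adjoint bundles are not semipositive}, Adv. Stud. Pure Math. \textbf{10} (1987), 167--178.
\bibitem{GL} L.~Ghidelli and J.~Lacini, \emph{Logarithmic bounds on Fujita's conjecture}, arXiv:2107.11705.
\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).
\bibitem{Han} J.~Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.
\bibitem{Heier} G.~Heier, \emph{Effective freeness of adjoint line bundles}, Doc. Math. \textbf{7} (2002), 31--42.
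\bibitem{Helmke} S.~Helmke, \emph{On Fujita's conjecture}, Duke Math. J. \textbf{88} (1997), 201--216.
\bibitem{Kawamata} Y.~Kawamata, \emph{On Fujita's freeness conjecture for $3$-folds and $4$-folds}, Math. Ann. \textbf{308} (1997), 491--505.
\bibitem{Kollar} J.~Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. \textbf{62}, Part 1 (1997), 221--287.
\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
\bibitem{OpenAI} OpenAI, \emph{Fujita's freeness conjecture}, preprint, September 23, 2026, \texttt{github.com/openai/math}.
\bibitem{Reider} I.~Reider, \emph{Vector bundles of rank $2$ and linear systems on algebraic surfaces}, Ann. of Math. \textbf{127} (1988), 309--316.
\bibitem{YZ} F.~Ye and Z.~Zhu, \emph{Global generation of adjoint line bundles on projective $5$-folds}, arXiv preprint, May 2014.
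\bibitem{YZ2} F.~Ye and Z.~Zhu, \emph{On Fujita's freeness conjecture in dimension $5$}, Adv. Math. \textbf{371} (2020), 107210.
\end{thebibliography}

\end{document}
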